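\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\md}{\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\fS}{\mathfrak S}

\title{Cauchy horizons arbitrarily close to every Kasner spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
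We prove that the curvature singularity of every non-flat vacuum Kasner spacetime of dimension $4$ is nonlinearly unstable. There are arbitrarily small smooth perturbations of the initial data on $\T^3$ whose development, over all but an arbitrarily small fraction of the torus, has bounded curvature and extends through a smooth Cauchy horizon. The perturbed spacetime passes through a finite chain of inhomogeneous Kasner transitions, which ends exactly at the flat Kasner solution.

We also prove that two commuting Killing vector fields with non-zero twist rule out Cauchy horizons, unless the spacetime is flat. This gives strong cosmic censorship, in its $C^2$ formulation, for $\T^2$-symmetric vacuum spacetimes on $\T^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fournodavlos, Rodnianski and Speck \cite{FRS23} proved that the Big Bang of a subcritical Kasner solution is stable. Every small perturbation of the data develops a singularity at which the Kretschmann scalar blows up, so that the development is $C^2$-inextendible. Franco-Grisales and Ringstr\"om \cite{FR26} have since obtained complete asymptotics for the Einstein-scalar field equations.

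No vacuum Kasner spacetime of dimension $4$ is subcritical. Petersen \cite{P26} recently determined all its non-decaying linear perturbations in the causal future of one observer. The leading one is the linearization of Taub's Bianchi II solution, which connects one Kasner spacetime to another. According to Belinski\v{\i}, Khalatnikov and Lifschitz (BKL) \cite{BKL70,BKL82}, a typical perturbation goes through infinitely many such transitions, while its curvature still blows up. One might therefore hope that the instability only changes the fine structure of the singularity, and that curvature blow-up and inextendibility hold in a full neighbourhood of the Kasner data. We show that this fails for every choice of exponents.

\begin{itemize}
\item Arbitrarily small smooth perturbations replace all but a small fraction of the Big Bang by a smooth Cauchy horizon, see Theorem~\ref{thm: main}.
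\item The main analytic tool is a description of a Kasner transition without symmetry, including the rotation of the Kasner axes predicted in \cite{BKL82}, which is precise enough to be iterated, see Theorem~\ref{thm: transition}.
\item In the presence of two commuting Killing vector fields with non-zero twist, there are no Cauchy horizons at all, except in flat spacetimes. This holds for data of any size, see Theorem~\ref{thm: SCC}.
\end{itemize}

\subsection{Kasner spacetimes}

\begin{definition}
Let $\T^3=\R^3/\Z^3$. A \emph{Kasner metric} on $(0,\infty)\times\T^3$ is a metric
\[
g_0=-\md t^2+\sum_{a=1}^3t^{2p_a}\md x_a^2,\qquad \sum_a p_a=\sum_a p_a^2=1 .
\]
\end{definition}

If some $p_a=1$, then $g_0$ is flat and extends through a Cauchy horizon at $t=0$. Otherwise, up to permutation,
\[
(p_1,p_2,p_3)=\frac{(-u,\ 1+u,\ u+u^2)}{1+u+u^2}
\]
for a unique $u\geq1$, and the Kretschmann scalar is a positive multiple of $t^{-4}$. A Kasner transition towards the Big Bang replaces $u$ by the larger of $u-1$ and $(u-1)^{-1}$. The flat solution $u=\infty$ is thus reached after finitely many transitions precisely when $u$ is rational.

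\subsection{Main results}

\subsubsection{The instability of the singularity}

\begin{thm}[Cauchy horizons near every Kasner spacetime]\label{thm: main}
Let $g_0$ be a non-flat Kasner metric, let $m\in\N$ and $\delta\in(0,1)$. There are a time $t_0\in(0,\delta)$, an open set $V\subset\T^3$ of measure greater than $1-\delta$, and a smooth vacuum metric $g$ on $[t_0,1]\times\T^3$, with spacelike $t$-slices and
\[
\|g-g_0\|_{C^m([t_0,1]\times\T^3)}<\delta,
\]
such that the maximal globally hyperbolic development $(M,g)$ of the data on $\{t=1\}$ has the following properties.
\begin{enumerate}[(a)]
\item Every scalar polynomial invariant of the curvature and its covariant derivatives is bounded on $J^-(\{t_0\}\times V)$.
\item $(M,g)$ is a proper open subset of a connected smooth vacuum spacetime, in which $J^-(\{t_0\}\times V)$ has compact closure. The boundary of $M$ in this extension is a smooth null hypersurface with closed generators, and there are closed timelike curves beyond it.
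\item From every point of $\{t_0\}\times V$, there is a past directed timelike curve in $M$ which winds around the torus infinitely many times.
\end{enumerate}
\end{thm}

\begin{remark}
Curvature blow-up, inextendibility and the existence of particle horizons thus all fail for data arbitrarily close to the Kasner data. This is consistent with strong cosmic censorship and with the BKL conjecture, which are statements about generic data. It shows that neither holds on a full neighbourhood of any vacuum Kasner solution, however many derivatives are used to define the neighbourhood.
\end{remark}

\begin{remark}
We make no claim about the development over the complement of $V$. On $J^-(\{t_0\}\times V)$, our solutions have a Killing vector field with closed orbits. This should be compared with the stability of the Kasner singularity under \emph{polarized} $U(1)$-symmetric perturbations, proved in \cite{FRS23}.
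\end{remark}

\subsubsection{Strong cosmic censorship with two Killing vector fields}

Consider smooth vacuum data on $\T^3$ which are invariant under the translations in two coordinate directions, and let $Y_1,Y_2$ be the corresponding Killing vector fields of the development. The vacuum equations imply that the \emph{twists}
\[
c_i:=*\big(Y_1^\flat\wedge Y_2^\flat\wedge\md Y_i^\flat\big),\qquad i=1,2,
\]
are constant. They both vanish in Gowdy spacetimes. When they do not, the singularity is expected to be oscillatory in general \cite{BIW01}.

\begin{thm}[Strong cosmic censorship in $\T^2$ symmetry]\label{thm: SCC}
Let $(M,g)$ be the maximal globally hyperbolic development of smooth $\T^2$-symmetric vacuum data on $\T^3$. If $(c_1,c_2)\neq(0,0)$ and $g$ is not flat, then $(M,g)$ is not isometric to a proper open subset of a connected Lorentzian $4$-manifold with $C^2$ metric.
\end{thm}

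The hypotheses define an open subset of the $\T^2$-symmetric data. It is also dense: on a level set of the orbit area, the constraints leave the twist and four functions free, subject to one integral condition which does not involve the twist \cite{BCIM97}.

\subsubsection{Relation to previous literature}

Moncrief \cite{M82} constructed an infinite-dimensional family of analytic vacuum spacetimes near a Cauchy horizon, see also \cite{KP21}. We continue some of these solutions far away from the horizon. Compact non-degenerate Cauchy horizons force the existence of a Killing vector field \cite{MI83,PR23}, which is one reason to regard them as exceptional. Horizons covering only part of the boundary occur in polarized Gowdy spacetimes \cite{CIM90}. Homogeneous vacuum spacetimes with Cauchy horizons are very special \cite{CR95,R00}. In particular, a Bianchi VIII or IX solution which is not locally rotationally symmetric has a curvature singularity, however close it comes to the flat Kasner solution. To the best of our knowledge, it was not known that extendible data accumulate at every Kasner solution.

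Chains of Kasner transitions have been constructed in the homogeneous setting in \cite{RT10,LHWG11,BD23}. Inhomogeneous transitions were obtained under Gowdy symmetry by Li \cite{L24}, and a single transition was studied as a formal power series by Reiterer and Trubowitz \cite{RT19}. The law for the rotation of the axes was derived heuristically by BKL, see \cite{BKL82}, and the description of a chain by a piecewise linear path is the billiard picture, see \cite{DHN03}. Our variables are related to those of \cite{vEE99,AHS11}. The idea of combining sharp estimates at low order with a rough energy estimate, whose growth rate is independent of the number of derivatives, is taken from \cite{FRS23}.

Strong cosmic censorship was proved for polarized Gowdy spacetimes in \cite{CIM90} and for $\T^3$-Gowdy spacetimes by Ringstr\"om \cite{R09}. In $\T^2$ symmetry, it was proved in the presence of collisionless matter by Dafermos and Rendall \cite{DR06} and Smulevici \cite{Sm08}. We follow \cite{DR06} in extending the Killing vector fields to the boundary, but we obtain the contradiction from the twist instead of the matter. The relation between twist and Killing horizons goes back to Carter \cite{C69}. The argument is short, but we have not found Theorem~\ref{thm: SCC} in the literature.

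\subsection{Outline of the proof}

It suffices to prove Theorem~\ref{thm: main} for rational $u$. Ending exactly at a Cauchy horizon is a condition of infinite codimension, so we start at the horizon and solve towards the future.

\textbf{Step 1:} In Section~\ref{sec: transitions}, we show that a solution with small spatial gradients stays close to an inhomogeneous Kasner state until a transition occurs, and we compute the state after the transition. The next transition is triggered by an exponentially small quantity, which has to be known with small \emph{relative} error. Eigenframes of the second fundamental form are not suitable for this, since the eigenvalues cross. We use instead a rotating frame in which all coefficients stay bounded.

\textbf{Step 2:} In Section~\ref{sec: horizon}, we choose horizon data which follow a prescribed chain of transitions. For homogeneous data, the coefficient that should trigger the second transition vanishes. We show that the coefficient of each transition contains exactly two more derivatives of the horizon data than the previous one. Hence none of them vanishes for a generic jet. After the last transition, the solution is close to the Kasner spacetime on very large sets, and we glue it into the torus.

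Theorem~\ref{thm: SCC} is proved in Section~\ref{sec: twist}, which is independent of the other sections.

\section{Kasner transitions without symmetry}\label{sec: transitions}

We work on $\Sigma_\rho:=\{x^2+y^2\leq\rho^2\}\times S^1_z$. No symmetry is assumed in this section. The letters $a,b,c$ denote distinct elements of $\{1,2,3\}$, while $d,e$ are arbitrary indices. There is no summation convention.

\subsection{The equations in a rotating frame}

Given vacuum data and an initial lapse, we write the development as
\[
g=-N^2\md\tau^2+h,\qquad \Box_g\tau=0,
\]
with $\tau$ increasing to the future. Let $K:=\frac12h^{-1}\pa_\tau h$, which is $N$ times the Weingarten map. The gauge condition and the vacuum equations give
\begin{equation}\label{eq: ADM}
\pa_\tau\log N=\tr K,\qquad \pa_\tau K=-\cR,\qquad \cR:=h^{-1}\big(N^2\mathrm{Ric}_h-N\,\mathrm{Hess}_hN\big).
\end{equation}
Causal curves have speed at most $1$ with respect to $\hat h:=N^{-2}h$, and
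\begin{equation}\label{eq: hat h}
\pa_\tau\hat h=-2\,\hat h\big((\tr K-K)\,\cdot\,,\cdot\big).
\end{equation}

Let $E_1,E_2,E_3$ be an $\hat h$-orthonormal frame, let $K_{de}$ be the components of $K$ in this frame, and write $k_a:=K_{aa}$. Given three functions $\beta_a$, we define
\begin{gather*}
\e_a:=e^{\beta_a},\qquad w_a:=\frac{\e_b\e_c}{\e_a},\qquad \beta_{ab}:=\beta_b-\beta_a,\\
X_a:=\e_a^{-1}E_a,\qquad P_{ab}:=\cosh(\beta_{ab})K_{ab}.
\end{gather*}
Note that $\e_a^2=w_bw_c$. Let $\omega^a$ be the coframe dual to $X_a$, and let $C^a_{de}:=\omega^a([X_d,X_e])$.

By \eqref{eq: hat h}, the frame stays orthonormal if
\[
\pa_\tau E_a=\sum_d\big(\tr K\,\delta_{ad}-K_{ad}+\Omega_{ad}\big)E_d
\]
with $\Omega$ antisymmetric. We propagate the frame and the functions $\beta_a$ by the choice
\begin{equation}\label{eq: gauge}
\Omega_{ab}:=\tanh(\beta_{ab})K_{ab},\qquad \pa_\tau\beta_a=k_b+k_c .
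\end{equation}
Then $\pa_\tau\log w_a=2k_a$, and $\log N-\frac12\sum_a\beta_a$ is independent of $\tau$.

\begin{lemma}\label{le: evolution}
With the choice \eqref{eq: gauge},
\begin{align}
\pa_\tau X_a&=-\sum_{d\neq a}\frac{P_{ad}}{\cosh^2\beta_{ad}}X_d,\label{eq: X}\\
\pa_\tau k_a&=2\sum_{d\neq a}\frac{\tanh\beta_{ad}}{\cosh^2\beta_{ad}}P_{ad}^2-\cR_{aa},\label{eq: k}\\
\pa_\tau P_{ab}&=\frac{\cosh\beta_{ab}\,(\tanh\beta_{ac}-\tanh\beta_{cb})}{\cosh\beta_{ac}\cosh\beta_{cb}}P_{ac}P_{cb}-\cosh(\beta_{ab})\cR_{ab}.\label{eq: P}
\end{align}
The coefficient of $P_{ac}P_{cb}$ is bounded by $4$.
\end{lemma}

\begin{proof}
Equation \eqref{eq: X} follows from $e^{\beta}(\tanh\beta-1)=-1/\cosh\beta$. By \eqref{eq: ADM}, the matrix of $K$ satisfies $\pa_\tau K_{de}=[\Omega,K]_{de}-\cR_{de}$, whose diagonal is \eqref{eq: k}. Off the diagonal,
\[
[\Omega,K]_{ab}=(k_b-k_a)\tanh(\beta_{ab})K_{ab}+(\tanh\beta_{ac}-\tanh\beta_{cb})K_{ac}K_{cb}.
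\]
Since $\pa_\tau\beta_{ab}=k_a-k_b$, the first term cancels against the derivative of $\cosh\beta_{ab}$. Finally, $\cosh\beta_{ab}\leq2\cosh\beta_{ac}\cosh\beta_{cb}$.
\end{proof}

We write $\star$ for any universal polynomial in the components of $X_d$, $\omega^d$, $\md\beta_d$, $\md\log N$ and their spatial derivatives. Here $\md$ is the spatial differential.

\begin{lemma}\label{le: curvature}
For any orthonormal frame and any functions $\beta_a$,
\begin{align}
\cR_{aa}&=\tfrac12(w_aC^a_{bc})^2-\tfrac12(w_bC^b_{ca})^2-\tfrac12(w_cC^c_{ab})^2+\sum_d\e_d^2\star,\label{eq: R diag}\\
\cosh(\beta_{ab})\cR_{ab}&=w_a^2\star+\,w_b^2\star+\sum_d\e_d^2\star .\label{eq: R off}
\end{align}
The momentum constraint takes the form
\begin{equation}\label{eq: momentum}
2k_aX_a\log N-X_a(k_b+k_c)+\sum_d(k_d-k_a)\big(X_a\beta_d+C^d_{ad}\big)=\mathcal P_a,
\end{equation}
where $\mathcal P_a$ is linear in $P$ and its first spatial derivatives, with coefficients which are sums of terms $\star$ multiplied by polynomials in the $\tanh\beta_{de}$.
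\end{lemma}

\begin{proof}
The components of $\cR$ are linear combinations, with constant coefficients, of $E$-derivatives and pairwise products of the quantities
\[
\hat h([E_b,E_c],E_a)=w_aC^a_{bc},\qquad \hat h([E_a,E_b],E_b)=\e_a\big(X_a\beta_b+C^b_{ab}\big),\qquad E_a\log N=\e_a\star .
\]
Applying $E_d$ produces another factor $\e_d$. When $E_d$ is replaced by $-E_d$, the quantities with a factor $w_1,w_2,w_3$ or $\e_d$ change sign, and the others do not. The formula for $\cR$ is covariant under these replacements. Hence $\cR_{aa}$ only contains the weights $w_dw_e$ and $\e_d^2$, and $\cR_{ab}$ only contains the weights
\[
\e_a\e_b,\qquad \e_cw_a,\qquad\e_cw_b,\qquad\e_cw_c .
\]
Multiplying these by $\e_b/\e_a$ gives $\e_b^2$, $w_a^2$, $\e_c^2$ and $\e_b^2$. Together with the same computation for $\e_a/\e_b$, this proves \eqref{eq: R off}. In $\cR_{aa}$, the weight $w_d^2$ only arises from squares of the first type of quantity. Their coefficients are given by the Ricci tensor of the Heisenberg group, which proves \eqref{eq: R diag}.

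Now evaluate $\mathrm{div}_h(K/N)-\md\tr(K/N)=0$ on $NX_a$. The diagonal part of $K$ contributes
\[
-X_a(k_b+k_c)+(k_b+k_c)X_a\log N+\sum_d(k_d-k_a)\big(X_a(\beta_d-\log N)+C^d_{ad}\big),
\]
which is the left-hand side of \eqref{eq: momentum}. The off-diagonal part contributes terms $(\e_d/\e_a)(X_dK_{ad}+K_{ad}\star)$ with $d\neq a$, and the term $\big((\e_b/\e_c)C^c_{ab}+(\e_c/\e_b)C^b_{ac}\big)K_{bc}$. These have the stated form, since $e^{\pm\beta}/\cosh\beta=1\pm\tanh\beta$.
\end{proof}

\subsection{Kasner states}

We consider families of solutions depending on a parameter $L\to\infty$, on time intervals of length $O(L)$. All $C^m$ norms refer to the spatial variables, and are taken uniformly in time.

\begin{definition}
A family of functions is \emph{bounded} if each of its $C^m$ norms is $O(1)$. It is \emph{moderate} if each $C^m$ norm is $O(e^{\delta L})$ for every $\delta>0$. It is \emph{negligible} if it is moderate and its $C^0$ norm is $O(e^{-cL})$ for some $c>0$. We write $f\approx f'$ if $f-f'$ is negligible.
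\end{definition}

By interpolation, spatial derivatives of negligible families are negligible. So are their time integrals and their products with moderate families.

Let $\cW:=(X,\omega,k,P,\md\beta,\md\log N)$. For fixed $s>0$ and $0<\rho'<\rho$, let
\[
Z_T:=\Big\{(\tau,x,y,z)\ \Big|\ 0\leq\tau<T,\ \sqrt{x^2+y^2}\leq\rho-\frac{\rho-\rho'}{sL}\,\tau\Big\}.
\]
The following estimate is proved in Appendix~\ref{sec: appendix}.

\begin{prop}[The rough estimate]\label{prop: rough}
Consider a family of vacuum solutions on $Z_{T_L}$, where $T_L\leq sL$, such that $\cW$ is bounded at $\tau=0$. Assume that there are constants $C_0,c_0>0$ with
\begin{equation}\label{eq: bootstrap}
\|\cW\|_{C^3}\leq C_0,\qquad w_d\leq C_0,\qquad -C_0L\leq\beta_d\leq-c_0L
\end{equation}
on $Z_{T_L}$. Then $\cW$ is moderate on $Z_{T_L}$, and for large $L$ the solution extends smoothly to $Z_T$ for some $T>T_L$.
\end{prop}

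\begin{definition}\label{def: state}
A \emph{Kasner state} on $\Sigma_\rho$ is a triple $\fS=(\mathsf k,\mathsf X,\ell)$, where $\mathsf X$ is a smooth frame, $\ell$ is a smooth function, and $\mathsf k\in\R^3$ satisfies $\sum_a\mathsf k_a=|\mathsf k|>0$. We write $q_a:=\mathsf k_b+\mathsf k_c\geq0$.

A family of vacuum data with lapse \emph{approximates $\fS$ at the position $W\in(-\infty,0)^3$} if there are $\hat h$-orthonormal frames and \emph{constants} $\beta_a$, $N_0$, depending on $L$, such that
\[
\log w_a=LW_a+O(1),\qquad X_a\approx\mathsf X_a,\qquad k_a\approx\mathsf k_a,\qquad P_{ab}\approx0,\qquad\log(N/N_0)\approx\ell .
\]
\end{definition}

The Kasner exponents of $\fS$ are $\mathsf k_a/|\mathsf k|$. We denote the structure functions of $\mathsf X$ by $\mathsf C^a_{de}$.

\begin{prop}[Kasner epochs]\label{prop: epoch}
Assume that a family of data on $\Sigma_\rho$ approximates $\fS$ at $W$, and that $W+2s\mathsf k\in(-\infty,0)^3$. Then, for large $L$, the solution exists on $[0,sL]\times\Sigma_{\rho'}$, and its data at $\tau=sL$ approximate $\fS$ at $W+2s\mathsf k$. Up to a negligible error, $\tr K-K\geq\min_dq_d$ throughout.
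\end{prop}

\begin{proof}
Fix $C_0$ large and $c_0$ small. Let $T_L\leq sL$ be maximal such that the solution exists on $Z_{T_L}$ and satisfies \eqref{eq: bootstrap} and $w_d\leq e^{-c_0L}$ there. By Proposition~\ref{prop: rough} and Lemma~\ref{le: curvature}, the curvature terms in \eqref{eq: k} and \eqref{eq: P} are negligible. Hence $|\pa_\tau P|\leq C|P|^2+O(e^{-cL})$, which gives $P\approx0$. It follows from \eqref{eq: X}, \eqref{eq: k}, \eqref{eq: gauge} and \eqref{eq: ADM} that
\[
X_a\approx\mathsf X_a,\qquad k_a\approx\mathsf k_a,\qquad\beta_a\approx\beta_a(0)+q_a\tau,\qquad\log(N/N_0)\approx\ell+|\mathsf k|\tau .
\]
In particular, $\log w_a=LW_a+2\mathsf k_a\tau+O(1)$. This improves the assumed bounds, so $T_L=sL$ for large $L$, and the assertions follow.
\end{proof}

\subsection{The transition}

\begin{definition}\label{def: transition}
Let $\fS$ be a Kasner state such that $\kappa:=\mathsf k_a>0$ and such that $\lambda:=\mathsf C^a_{bc}$ vanishes nowhere. Its \emph{transition in the direction $a$} is the Kasner state $\fS'$ given by
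\begin{equation}\label{eq: reflection}
\mathsf k_a':=-\mathsf k_a,\qquad\mathsf k_b':=\mathsf k_b+2\mathsf k_a,\qquad\mathsf k_c':=\mathsf k_c+2\mathsf k_a,
\end{equation}
and
\begin{equation}\label{eq: new frame}
\mathsf X_a':=\lambda^2(\mathsf X_a+\sigma_b\mathsf X_b+\sigma_c\mathsf X_c),\qquad\mathsf X_b':=\mathsf X_b,\qquad\mathsf X_c':=\mathsf X_c,\qquad\ell':=\ell+\log|\lambda| .
\end{equation}
Here $\sigma_b$ is defined by
\begin{equation}\label{eq: sigma}
(\mathsf k_b'-\mathsf k_a')\,\mathsf C^a_{bc}\,\sigma_b=2\kappa\,\mathsf X_c\log|\lambda|-2\mathsf k_c'\mathsf X_c\ell-\sum_d(\mathsf k_d'-\mathsf k_c')\mathsf C^d_{cd},
\end{equation}
and $\sigma_c$ by the same formula with $b$ and $c$ interchanged.
\end{definition}

Note that $\mathsf k_b'-\mathsf k_a'=q_c+2\kappa>0$. The functions $\sigma_b,\sigma_c$ describe the rotation of the Kasner axes.

\begin{thm}[Kasner transitions]\label{thm: transition}
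Let $\fS$ and $\fS'$ be as in Definition~\ref{def: transition}. Let $W\in\R^3$ satisfy $W_a=0$ and $W_b,W_c<0$, and let $s>0$ be sufficiently small, depending on $W$ and $\mathsf k$. Assume that a family of data on $\Sigma_\rho$ approximates $\fS$ at $W-s\mathsf k$. Then, for large $L$, the solution exists on $[0,sL]\times\Sigma_{\rho'}$, and its data at $\tau=sL$ approximate $\fS'$ at $W+s\mathsf k'$. Up to a negligible error, $\tr K-K\geq\min_dq_d$ throughout.
\end{thm}

\begin{proof}
We take $s$ so small that the $a$-th component is strictly the largest on the segments from $W$ to $W-s\mathsf k$ and to $W+s\mathsf k'$. Put
\[
\delta_b:=\e_a/\e_b=\sqrt{w_b/w_a},\qquad\delta_c:=\e_a/\e_c=\sqrt{w_c/w_a}.
\]
Fix $C_0$ large and $c_0$ small. Let $T_L\leq sL$ be maximal such that the solution exists on $Z_{T_L}$ and satisfies \eqref{eq: bootstrap} and $\delta_b,\delta_c\leq e^{-c_0L}$ there. By Proposition~\ref{prop: rough}, $\cW$ is moderate, and $\delta_b,\delta_c,w_b,w_c$ and all $\e_d$ are negligible.

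\textbf{Step 1: The frame.}
In the equation \eqref{eq: P} for $P_{bc}$, the coefficient of $P_{ba}P_{ac}$ is $O(\delta_b^2+\delta_c^2)$, and the curvature term is negligible by \eqref{eq: R off}. Hence $P_{bc}\approx0$. The functions $P_{ab}$ and $P_{ac}$ enter \eqref{eq: X} and \eqref{eq: k} with factors $O(\delta_b^2)$ and $O(\delta_c^2)$. Therefore $X_d\approx\mathsf X_d$ for all $d$, so $C^a_{bc}\approx\lambda$, and \eqref{eq: R diag} gives
\begin{equation}\label{eq: Bianchi II}
-\pa_\tau k_a\approx\pa_\tau k_b\approx\pa_\tau k_c\approx\tfrac12\lambda^2w_a^2 .
\end{equation}

\textbf{Step 2: The scale factors.}
The function $f:=\log w_a$ satisfies $\pa_\tau^2f\approx-\lambda^2e^{2f}$. Define the constant $\tau_*=\frac12sL+O(1)$ by $f(0)=-2\kappa\tau_*$, and let
\[
A:=1+\Big(\frac{\lambda}{4\kappa}\Big)^2e^{4\kappa(\tau-\tau_*)},\qquad\bar f:=2\kappa(\tau-\tau_*)-\log A .
\]
Then $\pa_\tau^2\bar f=-\lambda^2e^{2\bar f}$, and the initial values of $f-\bar f$ and $\pa_\tau(f-\bar f)$ are negligible. As long as $|f-\bar f|\leq1$, we have
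\[
|\pa_\tau^2(f-\bar f)|\leq Ce^{-4\kappa|\tau-\tau_*|}|f-\bar f|+O(e^{-cL}).
\]
The function $(1+|\tau-\tau_*|)e^{-4\kappa|\tau-\tau_*|}$ has bounded integral. Gr\"onwall's inequality, applied first on $\tau\leq\tau_*$ and then on $\tau\geq\tau_*$, therefore loses only a power of $L$. Thus $f\approx\bar f$ and $\pa_\tau f\approx\pa_\tau\bar f$. Since $k_a+k_b\approx q_c$ and $k_a+k_c\approx q_b$ by \eqref{eq: Bianchi II}, we obtain
\begin{equation}\label{eq: Taub}
\begin{gathered}
\beta_b\approx\beta_b(0)+q_b\tau,\qquad\beta_c\approx\beta_c(0)+q_c\tau,\qquad\beta_a\approx\beta_a(0)+q_a\tau+\log A,\\
k_b+k_c\approx q_a+\pa_\tau\log A,\qquad\log(N/N_0)\approx\ell+|\mathsf k|\tau+\tfrac12\log A .
\end{gathered}
\end{equation}
The off-diagonal entries of $K$ are negligible and $\pa_\tau A\geq0$, which gives the lower bound for $\tr K-K$.

By \eqref{eq: Taub}, all expressions $\star$ are bounded, with bounds independent of $C_0$ for large $L$. Equations \eqref{eq: P} and \eqref{eq: R off} now give $\pa_\tau P_{ab}\approx w_a^2\star$, where $\|w_a^2\|_{C^m}\leq C_me^{-4\kappa|\tau-\tau_*|}$ at time $\tau$. Hence $P_{ab}$, and likewise $P_{ac}$, is bounded independently of $C_0$. All the assumed bounds have been improved, so $T_L=sL$ for large $L$.

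At $\tau=sL$, we have $\log A\approx2\log|\lambda|+\mathrm{const}$. Consequently,
\[
k\approx\mathsf k',\qquad\log N\approx\ell'+\mathrm{const},\qquad\log w_d=L(W_d+s\mathsf k_d')+O(1).
\]

\textbf{Step 3: The new axes.}
From now on, we work on the slice $\tau=sL$. Rotate $E_a,E_b$ in their plane by the small angle $\theta$ with $\tan2\theta=2K_{ab}/(k_a-k_b)$, so that the new entry $K_{ab}$ vanishes. Since $\mathsf k_a'\neq\mathsf k_b'$, the quotient $\theta/\delta_b$ is bounded. Up to negligible errors, the rotation adds $(\theta/\delta_b)X_b$ to $X_a$ and does not change $X_b$, $X_c$ and $k$. It also adds a bounded multiple of $(\delta_b/\delta_c)K_{bc}=O(|P_{bc}|)$ to $P_{ac}$, and a bounded multiple of $\delta_b\delta_c\cosh\beta_{bc}=\frac12(\delta_b^2+\delta_c^2)$ to $P_{bc}$. Both are negligible. After the analogous rotation of $E_a,E_c$, we therefore have $P\approx0$.

Finally, we replace the $\beta_d$ by constants, moving their bounded spatially dependent parts into $X_d$. By \eqref{eq: Taub}, we can arrange that
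\[
X_a\approx\lambda^2(\mathsf X_a+\tilde\sigma_b\mathsf X_b+\tilde\sigma_c\mathsf X_c),\qquad X_b\approx\mathsf X_b,\qquad X_c\approx\mathsf X_c,
\]
with bounded families $\tilde\sigma_b,\tilde\sigma_c$, while still $P\approx0$. The structure functions of this frame satisfy
\[
C^a_{ca}\approx2\mathsf X_c\log|\lambda|+\mathsf C^a_{ca}-\lambda\tilde\sigma_b,\qquad C^b_{cb}\approx\mathsf C^b_{cb}+\lambda\tilde\sigma_b .
\]
The $c$-th component of the momentum constraint \eqref{eq: momentum} reads
\[
2\mathsf k_c'\mathsf X_c(\ell+\log|\lambda|)+(\mathsf k_a'-\mathsf k_c')C^a_{ca}+(\mathsf k_b'-\mathsf k_c')C^b_{cb}\approx0 .
\]
Since $\mathsf k_a'=-\kappa$, this says that $\tilde\sigma_b$ solves \eqref{eq: sigma} up to a negligible error. Thus $\tilde\sigma_b\approx\sigma_b$, and in the same way $\tilde\sigma_c\approx\sigma_c$.
\end{proof}

\section{From a Cauchy horizon to a Kasner spacetime}\label{sec: horizon}

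The goal of this section is to prove Theorem~\ref{thm: main}. We fix a rational number $u=m_1/m_2>1$, written in lowest terms.

\subsection{The chain of Kasner exponents}

\begin{lemma}\label{le: path}
There are vectors $\mathsf k^0=(1,0,0),\mathsf k^1,\dots,\mathsf k^J$, indices $a_0=1,a_1,\dots,a_{J-1}$ with $a_{j+1}\neq a_j$, times $0=s_0<\dots<s_{J+1}$, and a continuous path $W:[0,s_{J+1}]\to(-\infty,0]^3$, such that:
\begin{enumerate}[(i)]
\item $\mathsf k^j_{a_j}>0$, and $\mathsf k^{j+1}$ is obtained from $\mathsf k^j$ by \eqref{eq: reflection} with $a=a_j$. The vector $\mathsf k^J/|\mathsf k^J|$ consists of the Kasner exponents with parameter $u$.
\item $W'=2\mathsf k^j$ on $(s_j,s_{j+1})$.
\item $W_a(s)=0$ if and only if $(a,s)=(a_j,s_{j+1})$ for some $j<J$.
\item The component of $W(s_{J+1})$ with index $a_{J-1}$ is strictly the largest.
\end{enumerate}
\end{lemma}

\begin{proof}
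We construct everything backwards, and permute the axes at the end. Start from
\[
\mathsf k=\big(-m_1m_2,\ m_2(m_1+m_2),\ m_1(m_1+m_2)\big),
\]
for which the numbers $\sqrt{q_d}$ are $m_1+m_2$, $m_1$, $m_2$. The map \eqref{eq: reflection} is an involution. Applied to the negative component, it replaces $m_1+m_2$ by $|m_1-m_2|$ and preserves the other two numbers. Unless $m_1=m_2$, the result is again of the same form up to permutation. This is the subtractive Euclidean algorithm. It ends with the numbers $0,1,1$, that is, with a permutation of $\mathsf k=(1,0,0)$. A reflected component becomes positive, so consecutive indices are distinct.

Start the path at $(-1,-2,-2)$ and move with velocity $-2\mathsf k$. Exactly one component increases. When it reaches zero, reflect $\mathsf k$ and continue. After the last reflection, continue for a unit of time.
\end{proof}

\subsection{The non-degeneracy of the chain}

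Given a polynomial $\varphi(x,y)$, let $F(x,y):=\int_0^x\varphi(x',y)\,\md x'$, and let $\fS_0$ be the Kasner state
\[
\mathsf k^0=(1,0,0),\qquad\mathsf X^0_1=\pa_z,\qquad\mathsf X^0_2=\pa_x,\qquad\mathsf X^0_3=\pa_y+F\pa_z,\qquad\ell=0 .
\]
The only non-trivial bracket is $[\mathsf X^0_2,\mathsf X^0_3]=\varphi\mathsf X^0_1$. We write $\bar{\mathsf X}$ for the projection of a $z$-independent vector field $\mathsf X$ to the $(x,y)$-plane.

\begin{prop}\label{prop: nondegenerate}
There are a polynomial $\varphi$ and a $\rho>0$ such that, for $j=0,\dots,J-1$, the transition $\fS_{j+1}$ of $\fS_j$ in the direction $a_j$ is defined on $\Sigma_\rho$. In the state $\fS_J$, the two frame vectors with index different from $a_{J-1}$ have linearly independent projections.
\end{prop}

\begin{proof}
Let $\mathbb F$ be the field of rational functions in indeterminates $\varphi_\alpha$, $\alpha\in\N_0^2$, which stand for the derivatives of $\varphi$. We consider vector fields whose coefficients with respect to $\mathsf X^0$ lie in $\mathbb F$. The \emph{order} of $f\in\mathbb F$ is the largest $|\alpha|$ such that $f$ depends on $\varphi_\alpha$, and constants have order $-1$.

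Suppose that $f$ has order $n\geq0$, that the coefficients of $\mathsf X$ have order at most $n$, and that $\bar{\mathsf X}\neq0$. Then $\mathsf Xf$ has order exactly $n+1$, because
\begin{equation}\label{eq: symbol}
\sum_{|\alpha|=n+1}\frac{\pa(\mathsf Xf)}{\pa\varphi_\alpha}\xi^\alpha=(\bar{\mathsf X}\cdot\xi)\sum_{|\alpha|=n}\frac{\pa f}{\pa\varphi_\alpha}\xi^\alpha\neq0\quad\text{in }\mathbb F[\xi_1,\xi_2].
\end{equation}

We prove the following statements about $\fS_j$ by induction on $j\leq J-1$, where $a=a_j$:
\begin{enumerate}
\item The coefficients of the frame and of $\md\ell$ lie in $\mathbb F$ and have order at most $2j-1$.
\item The function $\lambda=\mathsf C^a_{bc}$ has order exactly $2j$. In particular, $\lambda\neq0$.
\item $\bar{\mathsf X}_b\wedge\bar{\mathsf X}_c\neq0$.
\end{enumerate}
They hold for $j=0$, where $\lambda=\pm\varphi$. Assume that they hold for some $j<J-1$, and label the indices so that $b=a_{j+1}$. By (1), all structure functions have order at most $2j$. By \eqref{eq: symbol}, the first term on the right-hand side of \eqref{eq: sigma} has order $2j+1$, while the other terms have lower order. Hence $\sigma_b$, and likewise $\sigma_c$, has order exactly $2j+1$. By \eqref{eq: new frame}, this gives (1) for $j+1$.

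The $b$-th element of the new coframe is $\omega^b-\sigma_b\omega^a$, where $\omega^d$ is dual to $\mathsf X_d$. Therefore
\[
\mathsf C'^{\,b}_{ca}=\lambda^2\Big(\mathsf X_c\sigma_b+(\omega^b-\sigma_b\omega^a)\big([\mathsf X_c,\mathsf X_a]+\sigma_b[\mathsf X_c,\mathsf X_b]\big)\Big).
\]
By \eqref{eq: symbol}, $\mathsf X_c\sigma_b$ has order $2j+2$. Everything else has order at most $2j+1$, which gives (2). Finally,
\[
\bar{\mathsf X}_c'\wedge\bar{\mathsf X}_a'=\lambda^2\big(\bar{\mathsf X}_c\wedge\bar{\mathsf X}_a+\sigma_b\,\bar{\mathsf X}_c\wedge\bar{\mathsf X}_b\big)
\]
has order exactly $2j+1$, which gives (3).

The construction of $\fS_1,\dots,\fS_J$ involves finitely many elements of $\mathbb F$. Choose $\varphi$ such that the numerators and denominators of the non-zero ones do not vanish on its jet at the origin, and then choose $\rho$ small. The last assertion follows from (3) for $j=J-1$, since a transition preserves $\mathsf X_b$ and $\mathsf X_c$.
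\end{proof}

\begin{remark}
For $\fS_1$, one finds $\mathsf C^2_{31}=\frac23\varphi_{yy}-\frac89\varphi_y^2/\varphi$. If $\varphi$ is constant, this vanishes, and the chain stops at $u=1$. That case is the locally rotationally symmetric Bianchi II solution.
\end{remark}

\subsection{The solution near the horizon}

We use the following case of Moncrief's existence theorem \cite{M82}.

\begin{thm}[Moncrief]\label{thm: Moncrief}
Let $B_0$ be a real analytic one-form, defined near a point of the $(\tilde x,\tilde y)$-plane. There is a unique germ of a vacuum metric of the form
\begin{equation}\label{eq: Moncrief}
g=e^{-2\gamma}\big(-\det(\bar h)\,\md r^2+\bar h\big)+r^2e^{2\gamma}(\md\tilde z+B)^2,\qquad r>0,
\end{equation}
where the function $\gamma$, the one-form $B$ and the metric $\bar h$ on the plane are analytic in $(r^2,\tilde x,\tilde y)$ near $r=0$, and equal $0$, $B_0$ and $\md\tilde x^2+\md\tilde y^2$ at $r=0$.
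\end{thm}

The theorem is proved by a Cauchy--Kovalevskaya argument for a Fuchsian system. This argument is local, and parameters can be included as additional spatial variables. If $B_0$ depends analytically on parameters, then the solution is therefore jointly analytic in the coordinates and the parameters.

The function $\log r$ is harmonic for \eqref{eq: Moncrief}. In the coordinates $\varrho:=r^2$ and $v:=\tilde z-\log r$,
\begin{equation}\label{eq: extension}
g=\frac{e^{2\gamma}-e^{-2\gamma}\det\bar h}{4\varrho}\,\md\varrho^2+e^{2\gamma}\big(\md\varrho\,(\md v+B)+\varrho\,(\md v+B)^2\big)+e^{-2\gamma}\bar h .
\end{equation}
This is an analytic Lorentzian metric across $\varrho=0$, and it is vacuum by analyticity. The Killing vector field $\pa_v=\pa_{\tilde z}$ generates the null hypersurface $\{\varrho=0\}$, and is timelike for $\varrho<0$.

With $W:=W(0)$ from Lemma~\ref{le: path}, define the negligible constants
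\[
\eta_a:=e^{L(W_b+W_c)/2},\qquad\nu:=\frac{\eta_2\eta_3}{\eta_1}=e^{LW_1}.
\]
We apply Theorem~\ref{thm: Moncrief} with
\[
\tilde z=z/\eta_1,\qquad\tilde x=x/\eta_2,\qquad\tilde y=y/\eta_3,\qquad B_0=-\eta_1^{-1}F\,\md y .
\]

\begin{lemma}\label{le: start}
There is an $r_0>0$ such that, for large $L$, this solution exists on $(0,r_0]\times\Sigma_\rho$. With $\tau:=\log(r/r_0)$, its data at $\tau=0$ approximate $\fS_0$ at $W(0)$.
\end{lemma}

\begin{proof}
Centre the coordinates $\tilde x,\tilde y$ at a point $(x_0,y_0)$ of the disc. Then
\[
\md B_0=-\nu\,\varphi(x_0+\eta_2\tilde x,\ y_0+\eta_3\tilde y)\,\md\tilde x\wedge\md\tilde y .
\]
After adding a function of $\tilde x,\tilde y$ to $\tilde z$, we may assume that $B_0$ is polynomial in the coordinates and in the parameters $(x_0,y_0,\nu,\eta_2,\eta_3)$, and that it vanishes for $\nu=0$. We now regard these parameters as independent. It follows that the values of $\gamma$, $\bar h$ and $B-B_0$ at the centre are analytic functions of $(r^2,x_0,y_0,\nu,\eta_2,\eta_3)$, for $(x_0,y_0)$ in the closed disc and $(r^2,\nu,\eta_2,\eta_3)$ in a fixed neighbourhood of zero. By uniqueness, the local solutions fit together. This gives $r_0$.

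The frame $V_a:=\eta_a\mathsf X^0_a$ is dual to $(\md\tilde z+B_0,\md\tilde x,\md\tilde y)$. Let $E_a=\sum_dG_{ad}V_d$ be its Gram--Schmidt orthonormalization with respect to $\hat h$ at $r=r_0$. The entries of $G$ and $K$, and the lapse, are analytic in the parameters. For $\nu=0$ the metric is flat, with
\[
G=\diag(1,r_0,r_0),\qquad K=\diag(1,0,0),\qquad N=r_0 .
\]
The reflections of $\tilde z$, $\tilde x$ and $\tilde y$ reverse $V_1$, $V_2$ and $V_3$, respectively. They act on the parameters by reversing the sign of $\nu$, of $(\nu,\eta_2)$ and of $(\nu,\eta_3)$, respectively. By uniqueness, the entries of $G$ and $K$ with index sets $\{1,2\}$, $\{1,3\}$ and $\{2,3\}$ are therefore divisible by
\[
\nu\eta_3,\qquad\nu\eta_2,\qquad\eta_2\eta_3,
\]
respectively. Multiplying any of these by the corresponding ratio $(\eta_b/\eta_a)^{\pm1}$ gives one of the negligible numbers $\nu^2,\eta_2^2,\eta_3^2$. Definition~\ref{def: state} is thus satisfied with $(\e_1,\e_2,\e_3)=(\eta_1,r_0\eta_2,r_0\eta_3)$.
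\end{proof}

\subsection{The Kasner limit}

Starting from Lemma~\ref{le: start}, we apply Proposition~\ref{prop: epoch} and Theorem~\ref{thm: transition} alternately along the path of Lemma~\ref{le: path}. This is possible by Proposition~\ref{prop: nondegenerate}. By uniqueness, the solution and the frames are independent of $z$, and we lift them to $z\in\R$. We obtain vacuum spacetimes
\[
M_L=(-\infty,\tau_L]\times D\times\R,\qquad\tau_L=s_{J+1}L,
\]
where $D$ is a fixed open disc. The metric is given by \eqref{eq: Moncrief} for $\tau\leq0$, and the data at $\tau_L$ approximate $\fS_J$ at $W(s_{J+1})$. In the next proposition, $\mathsf k$ and $q_d$ refer to $\fS_J$, and $a=a_{J-1}$, so that $\mathsf k_a<0$. We order the other two indices so that $\mathsf k_b<\mathsf k_c$.

\begin{prop}\label{prop: limit}
The spacetimes $M_L$ have the following properties.
\begin{enumerate}[(i)]
\item For every $R>0$ and large $L$, there are coordinates $\zeta\in\R\times(-R,R)^2$ on a subset of the slice $\tau=\tau_L$, such that $\pa_{\zeta_1}$ is a constant multiple of $\pa_z$ and, in $C^\infty$ as $L\to\infty$,
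\[
\hat h\to\sum_i\md\zeta_i^2,\qquad K\to\diag(\mathsf k_a,\mathsf k_b,\mathsf k_c),\qquad N/N|_{\zeta=0}\to1 .
\]
\item For large $L$, the projection to $D$ of any causal curve in $M_L$ has length at most $5/\min_dq_d$ with respect to the quotient metric of $\hat h(\tau_L)$.
\end{enumerate}
\end{prop}

\begin{proof}
Since the $E_d$ are negligible, a ball of fixed $\hat h$-radius around the origin shrinks to the origin, and $E$-derivatives of bounded families are negligible. The structure functions of the frame $E$ are negligible as well. By Proposition~\ref{prop: nondegenerate}, $\omega^a(\pa_z)$ is bounded away from zero. Let $Y$ be the constant multiple of $\pa_z=\sum_d\e_d^{-1}\omega^d(\pa_z)E_d$ whose $E_a$-component at the origin is $1$. Its other two components are negligible, by Lemma~\ref{le: path}(iv).

Define the coordinates by the flows
\[
\zeta\mapsto\exp(\zeta_1Y)\exp(\zeta_2E_b)\exp(\zeta_3E_c)(0).
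\]
The projection of this point to $D$ is $\exp(\e_b\zeta_2\bar X_b)\exp(\e_c\zeta_3\bar X_c)(0)$, and $\bar X_b,\bar X_c$ converge to independent vector fields. The map is therefore an embedding for large $L$. In these coordinates, $Y=\pa_{\zeta_1}$ and $E_b=\pa_{\zeta_2}$. The vector field $E_c$ equals $\pa_{\zeta_3}$ at $\zeta_2=0$, and $\pa_{\zeta_2}E_c=[E_b,E_c]$. This is a linear ODE for $E_c$, whose coefficients tend to zero together with all their frame derivatives. Induction on the number of derivatives gives $E_c\to\pa_{\zeta_3}$ in $C^\infty$. Hence $E_a\to\pa_{\zeta_1}$, and (i) follows.

Let $\mu:=\frac12\min_dq_d>0$. Up to a negligible error, $\tr K-K$ is non-negative on $[0,\tau_L]$, and it is at least $2\mu$ on a final interval of length $cL$. By \eqref{eq: hat h},
\[
|\cdot|_{\hat h(\tau_L)}\leq2e^{-\mu\min(\tau_L-\tau,\,cL)}\,|\cdot|_{\hat h(\tau)},\qquad0\leq\tau\leq\tau_L .
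\]
The part of a causal curve in $\tau\geq0$ thus contributes at most $2/\mu+o(1)$. By \eqref{eq: Moncrief}, the projection of the part in $\tau\leq0$ has length $O(1)$ with respect to the quotient metric of $\hat h(0)$, so it contributes $o(1)$.
\end{proof}

\subsection{Proving the instability}

We use the local deformation theorem for the constraint equations, due to Corvino and Schoen \cite{CS06} and Chru\'sciel and Delay \cite{CD03}. Recall that Killing initial data correspond to Killing vector fields of the development.

\begin{thm}[Corvino--Schoen, Chru\'sciel--Delay]\label{thm: gluing}
Let $\mathcal G$ be a compact connected domain with smooth boundary in a smooth vacuum initial data set, with no non-trivial Killing initial data on $\mathcal G$. Consider smooth data which converge to the given ones in $C^\infty$ near $\mathcal G$ as $L\to\infty$, and which satisfy the vacuum constraints outside a fixed compact subset of the interior of $\mathcal G$. Then, for every $m'\in\N$ and large $L$, they can be made vacuum by smooth corrections which are supported in $\mathcal G$ and tend to zero in $C^{m'}$.
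\end{thm}

The translations of the Kasner spacetime obstruct a direct application. We remove them by imposing a parity symmetry, as in \cite{CD02}.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
\textbf{Step 1: The choice of parameters.}
Order the exponents so that $p_1<0<p_2\leq p_3$. In the $(x_2,x_3)$-plane, choose a smoothly embedded closed disc $\Delta\subset(0,\frac12)\times(0,1)$ of area greater than $\frac12-\frac\delta4$. For $d>0$, let $\Delta_d$ be the set of points of $\Delta$ at distance greater than $d$ from $\pa\Delta$. Fix $d$ such that $\Delta_{3d}$ has area greater than $\frac12-\frac\delta2$, and put
\[
V:=S^1\times\big(\Delta_{3d}\cup(-\Delta_{3d})\big).
\]
Choose $t_0\in(0,\delta)$ with
\begin{equation}\label{eq: t0}
\frac{6\,t_0^{1-p_3}}{1-p_3}<d .
\end{equation}
This is an open condition on the exponents. After a change of $g_0$ which is arbitrarily small on $[t_0,1]\times\T^3$, we may therefore assume that $u>1$ is rational.

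\textbf{Step 2: The gluing.}
Multiply the metric of $M_L$ by a constant, and make an affine change of the coordinates $\zeta$. By Proposition~\ref{prop: limit}(i), we can arrange that the data on the final slice converge on $\R\times[0,1]^2$ to the data of $g_0$ at $t=t_0$, with $\pa_{x_1}$ a constant multiple of $\pa_z$. Divide $M_L$ by the isometry which acts as $x_1\mapsto x_1+1$. By Proposition~\ref{prop: limit}(ii) and \eqref{eq: t0}, if the projection of a causal curve meets $\Delta$, then its diameter in the coordinates $(x_2,x_3)$ is less than $d$, as long as it stays in $[0,1]^2$.

Using a fixed cut-off function, we interpolate between these data near $S^1\times\Delta$ and the Kasner data outside a compact subset of $S^1\times(0,\frac12)\times(0,1)$. We extend the result to $\T^3$ so that it is invariant under $\iota(x):=-x$. Let $\tilde{\mathcal G}$ be the complement in $\T^3$ of the interiors of $S^1\times(\pm\Delta)$ and of small open balls around the eight fixed points of $\iota$. It is connected, and $\iota$ acts freely on it.

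A local Killing vector field of $g_0$ preserves the Kretschmann scalar, and hence $t$. It then preserves the Weingarten map, which has distinct eigenvalues, so it is a translation. No non-zero translation is invariant under $\iota$. Theorem~\ref{thm: gluing} therefore applies to $\tilde{\mathcal G}/\iota$. We obtain smooth vacuum data on $\T^3$ which agree with the data from $M_L$ on $S^1\times\Delta$, agree with their mirror image on $S^1\times(-\Delta)$, and converge to the Kasner data in $C^{m'}$. Take $m'$ large, and then fix $L$ large. Cauchy stability gives a vacuum metric $g$ on $[t_0,1]\times\T^3$, with spacelike slices and $\|g-g_0\|_{C^m}<\delta$, which induces these data at $t=t_0$.

\textbf{Step 3: The extension.}
Let $M'$ be the part of the quotient of $M_L$ that lies over $\Delta_d$. By Step 2, it is contained in the past domain of dependence of the interior of $S^1\times\Delta$. We may thus regard it as a subset of the maximal development $M$. Its mirror image is a disjoint subset of $M$.

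We claim that a sequence of points in $M'$ with $r\to0$ cannot converge in $M$. From each point of the sequence, follow the two curves with constant $(x,y)$ and $\md\tilde z/\md r=\pm(2r)^{-1}$ up to a fixed small value of $r$, and then follow $\pa_\tau$ to the slice $t=t_0$. By \eqref{eq: Moncrief}, these curves are timelike. Together with an arc of an $x_1$-circle, they form a loop, whose winding number around this circle tends to infinity along the sequence. If the sequence converged, then by global hyperbolicity the curves would lie in a fixed compact set, and would have uniformly bounded length in an auxiliary Riemannian metric. This is impossible, since the $x_1$-circle is non-zero in $H_1(M;\R)$. The claim follows.

Consider the manifold $\{|\varrho|<\varrho_0\}\times\Delta_d\times S^1_v$ with the metric \eqref{eq: extension}, for a small $\varrho_0>0$. Attach it to $M$ along $\{\varrho>0\}\subset M'$, and do the same for the mirror image. By the claim, the result is Hausdorff. It is a connected smooth vacuum extension of $M$. The $v$-circles are closed null generators at $\varrho=0$, and closed timelike curves for $\varrho<0$.

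A past directed causal curve from $\{t_0\}\times S^1\times\Delta_{3d}$ stays over $\Delta_{2d}$ as long as it is in $M'$. By the claim, it cannot leave $M'$ within $M$. Hence $J^-(\{t_0\}\times V)$ is contained in the part of $\{\varrho\geq0,\ \tau\leq\tau_L\}$ over $\overline{\Delta_{2d}}$ and its mirror image, which is a compact subset of the extension. This proves (b), and (a) follows. The curves used in the proof of the claim, continued to $r=0$, prove (c).
\end{proof}

\section{Two Killing vector fields with twist}\label{sec: twist}

The proof of Theorem~\ref{thm: SCC} uses two known results. The first concerns the area of the orbits,
\[
R:=\sqrt{g(Y_1,Y_1)g(Y_2,Y_2)-g(Y_1,Y_2)^2}.
\]
By \cite{BCIM97}, the level sets of $R$ are Cauchy hypersurfaces which foliate $M$. By \cite{IW03}, the range of $R$ is $(0,\infty)$ under the hypotheses of Theorem~\ref{thm: SCC}.

The second describes the boundary of a globally hyperbolic spacetime $M$ in a proper extension, see \cite{S18}. There are a chart of the extension, with coordinates $(\xi_0,\xi)$ in a box and $\pa_{\xi_0}$ timelike, and a Lipschitz function $f$, such that $\mathcal O:=\{\xi_0<f(\xi)\}$ is contained in $M$, while $\cH:=\{\xi_0=f(\xi)\}$ is contained in $\pa M$ and is achronal in the chart.

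\begin{proof}[Proof of Theorem~\ref{thm: SCC}]
Assume that there is a $C^2$ extension, and let $\mathcal O$ and $\cH$ be as above. We shrink the chart whenever necessary.

\textbf{Step 1: The Killing vector fields at the boundary.}
The pair $(Y_i,\nabla Y_i)$ satisfies the Killing transport equations. These are linear, and their coefficients are the Christoffel symbols and the curvature, which are continuous on the chart. Since $\mathcal O$ is a Lipschitz domain, $Y_i$ and $\nabla Y_i$ are bounded and Lipschitz on $\mathcal O$. Hence $Y_i$ extends to a $C^1$ vector field on the chart. Its integral curves through points of $\mathcal O$ cannot reach $\cH$, since $Y_i$ is complete on $M$. The local flow therefore preserves $\mathcal O$ and $\cH$. Thus $Y_1,Y_2\in T_p\cH$ at every point $p$ where $\cH$ is differentiable.

The function $R^2$ extends continuously to $\cH$. The $\xi_0$-lines ending on $\cH$ are timelike curves without endpoint in $M$, so $R$ tends to $0$ or $\infty$ along them. Hence $R=0$ on $\cH$. The formulas for the constants $c_i$ hold on $\cH$ by continuity. Since $(c_1,c_2)\neq(0,0)$, the vectors $Y_1,Y_2$ are linearly independent on $\cH$, and so they span a null plane. After relabelling, we may assume that $g(Y_2,Y_2)>0$ on the chart. Then
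\[
\psi:=\frac{g(Y_1,Y_2)}{g(Y_2,Y_2)},\qquad\Lambda:=Y_1-\psi Y_2
\]
are of class $C^1$, and $\Lambda$ is null and non-zero on $\cH$.

The tangent spaces of $\cH$ contain $\Lambda$, and by achronality they contain no timelike vector. They are therefore equal to $\Lambda^\perp$. So the pull-back of $\Lambda^\flat$ by the Lipschitz map $\xi\mapsto(f(\xi),\xi)$ vanishes almost everywhere. Since this pull-back commutes with $\md$, we conclude that $\md\Lambda^\flat$ vanishes on $T_p\cH$ for almost every $p$.

\textbf{Step 2: The twist.}
Fix such a point $p$, and let $Y:=Y_1-\psi(p)Y_2$. This is a combination with constant coefficients, and $Y=\Lambda$ at $p$. By Step 1,
\begin{equation}\label{eq: dY}
\md Y^\flat=\md\psi\wedge Y_2^\flat\quad\text{on }T_p\cH .
\end{equation}
Choose a unit vector $e\in T_p\cH$ orthogonal to $Y_2$. Let $Z$ be any constant linear combination of $Y_1$ and $Y_2$. At $p$, we have $Y_1^\flat\wedge Y_2^\flat=Y^\flat\wedge Y_2^\flat$, and the kernel of this two-form is spanned by $Y$ and $e$. The twist $*(Y_1^\flat\wedge Y_2^\flat\wedge\md Z^\flat)$ is therefore a non-zero multiple of $\md Z^\flat(Y,e)$. The Killing equations, $[Y,Z]=0$ and \eqref{eq: dY} give
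\begin{equation}\label{eq: twist}
\md Z^\flat(Y,e)=2g(\nabla_YZ,e)=2g(\nabla_ZY,e)=\md Y^\flat(Z,e)=-\md\psi(e)\,g(Y_2,Z).
\end{equation}

For $Z=Y$, the right-hand side vanishes. Hence $c_1=\psi(p)c_2$ for almost every $p\in\cH$. Since $(c_1,c_2)\neq(0,0)$, it follows that $c_2\neq0$ and that $\psi$ is constant on $\cH$. But then $\md\psi(e)=0$, and \eqref{eq: twist} with $Z=Y_2$ gives $c_2=0$. This is a contradiction.
\end{proof}

\appendix
\section{The rough energy estimate}\label{sec: appendix}

In this appendix, all indices are arbitrary, repeated indices are summed, and $\epsilon_{abc}$ is the permutation symbol.

Let $F_a$ be the $\hat h$-orthonormal frame which equals $E_a$ at $\tau=0$ and is propagated with $\Omega=0$. Then $e_0:=N^{-1}\pa_\tau$ and $e_a:=N^{-1}F_a$ form an orthonormal frame for $g$, with $g(\nabla_{e_0}e_a,e_b)=0$. The remaining connection coefficients are
\[
\chi_{ab}:=g(\nabla_{e_a}e_0,e_b),\qquad\Gamma_{ab}:=\tfrac12\epsilon_{bcd}\,g(\nabla_{e_a}e_c,e_d),\qquad\alpha_b:=g(\nabla_{e_0}e_0,e_b)=e_b\log N .
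\]
In vacuum, the curvature tensor satisfies
\[
R_{0a0b}=-\tfrac14\epsilon_{acd}\epsilon_{bef}R_{cdef},\qquad\epsilon_{bef}R_{0aef}=\epsilon_{acd}R_{cd0b}.
\]
Write $\equiv$ for equality up to terms which are quadratic in $(\chi,\Gamma,\alpha)$ with constant coefficients. These two identities give the first two of the equations
\[
e_0\chi_{ab}\equiv e_a\alpha_b-\epsilon_{acd}\,e_c\Gamma_{db},\qquad e_0\Gamma_{ab}\equiv\epsilon_{acd}\,e_c\chi_{db},\qquad e_0\alpha_b\equiv e_a\chi_{ab}.
\]
The third follows from the gauge condition $e_0\log N=\tr\chi$ and the momentum constraint. The system is symmetric. Multiplying it by $N^2$, we find that $U:=N(\chi,\Gamma,\alpha)$ satisfies
\[
\pa_\tau U=\mathsf A^aF_aU+Q(U),
\]
where the matrices $\mathsf A^a$ are constant and symmetric, and $Q$ is quadratic.

\begin{proof}[Proof of Proposition~\ref{prop: rough}]
We have $E_a=O_{ab}F_b$, where $O$ is orthogonal and $\pa_\tau O=\Omega O$. The collection $\mathcal V:=(U,F,O,\beta)$ solves a system
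\begin{equation}\label{eq: system}
\pa_\tau\mathcal V=\mathsf A^aF_a\mathcal V+H(\mathcal V),
\end{equation}
where $\mathsf A^a$ only acts on $U$. Here $H$ is polynomial in $U$, $F$, $O$ and the $\tanh\beta_{ab}$, and the equation for $F$ is linear in $F$.

By \eqref{eq: bootstrap}, $\Omega$ is bounded in $C^3$. Since it is antisymmetric, $\|O\|_{C^3}=O(L^3)$. It follows that $\|F\|_{C^2}=O(e^{-c_0L/2})$, that $|U|$ is bounded in terms of $C_0$, and that the first spatial derivatives of $\mathcal V$ are $O(L^3)$. The lateral boundary of $Z_{T_L}$ moves inwards with speed comparable to $L^{-1}$, which is much larger than $|F|$. It is therefore spacelike, and it contributes with the favourable sign to energy estimates for \eqref{eq: system}.

Multiply the spatial coordinates by $e^{\sqrt L}$. This preserves the form of \eqref{eq: system}. In the new coordinates, $F$ and the first spatial derivatives $\pa\mathcal V$ tend to zero uniformly as $L\to\infty$. Let $I_l(\tau)$ be the sum of $\|\pa^{\mathbf j}\mathcal V\|_{L^2}^2$ over $1\leq|\mathbf j|\leq l$, taken on the slices of $Z_{T_L}$. The Gagliardo--Nirenberg inequalities hold uniformly on these slices, and give
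\[
\big\|[\pa^{\mathbf j},F_a]U\big\|_{L^2}+\big\|\pa^{\mathbf j}H(\mathcal V)-H'(\mathcal V)\pa^{\mathbf j}\mathcal V\big\|_{L^2}\leq C_l\|\pa\mathcal V\|_{L^\infty}I_l^{1/2}.
\]
Consequently,
\[
\pa_\tau I_l\leq\big(C_1+C_l\|\pa\mathcal V\|_{L^\infty}\big)I_l,
\]
where $C_1$ only depends on $\sup|H'(\mathcal V)|$, and not on $l$. For each $l$, the bracket is at most $C_1+1$ when $L$ is large.

Returning to the original coordinates costs a factor $e^{O(\sqrt L)}$. The quantities $X$ and $P$ are obtained from $\mathcal V$ using the weights $e^{\pm\beta_d}\leq e^{C_0L}$, the coframe $\omega$ is bounded in $C^0$, and $\md\log N-\frac12\sum_d\md\beta_d$ is independent of $\tau$. The Moser inequalities thus give a constant $C_2$, independent of $l$, such that
\[
\|\cW\|_{H^l}=O(e^{C_2L})\quad\text{for every }l .
\]
Interpolating with the $C^0$ bound in \eqref{eq: bootstrap}, and taking $l$ large, we conclude that $\cW$ is moderate.

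For fixed large $L$, the same energy inequalities bound all derivatives of $\mathcal V$ up to $\tau=T_L$. The functions $N$ and $\det F$ satisfy linear ODEs, so they stay non-zero. The solution therefore induces smooth vacuum data on the closed final slice. Extend these data smoothly beyond the boundary, without regard to the constraints, solve the reduced Einstein equations in wave gauge, and construct $\tau$ and the frames for the resulting metric. This metric is vacuum in the domain of dependence of the final slice. Since the lateral boundary is spacelike, this extends the solution to $Z_T$ for some $T>T_L$.
\end{proof}

\end{document}
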